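\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\swapnumbers
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}
\newtheorem{example}[subsubsection]{Example}
\newcommand{\A}{\mathbb A}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\GSp}{\operatorname{GSp}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\bs}{\backslash}

\begin{document}
\title{Negligible orbits and the Rankin--Selberg method\\ for spherical varieties}
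\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Sakellaridis conjectured that the integral of a cusp form against the theta series of an affine spherical variety continues meromorphically. He proved this for wavefront pre-flag bundles of trivial arithmetic multiplicity, assuming the continuation of an auxiliary $L$-function. We prove it: (i) for all pre-flag bundles, with none of these hypotheses, and (ii) for all smooth affine spherical varieties of arbitrary reductive groups, with control of the poles. Our test functions need not vanish off the open orbit. We also show (iii) that for such functions the stronger form of the conjecture is false, already for $3\times3$ matrices. The main tool is a vanishing theorem for periods of cusp forms over stabilizers of boundary points.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Goals}
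Many integral representations of automorphic $L$-functions are instances of one construction, due to Sakellaridis \cite{Sa}. Let $G$ be a connected reductive group over a number field $k$, with connected centre $Z$, and let $X$ be an affine spherical $G$-variety with open orbit $X^+$. Following \cite{Sa}, one arranges that $Z$ is the connected group $\mathcal Z(X)$ of $G$-automorphisms of $X$. A ``Schwartz function'' $\Phi$ has a theta series $\theta(\Phi,g)=\sum_{x\in X^+(k)}\Phi(xg)$. For a cusp form $\phi$ and a sufficiently positive idele class character $\omega$, one forms
\begin{equation}\label{integrals}
\mathcal P(\Phi,\phi,\omega)=\int_{[G]}\phi\omega(g)\,\theta(\Phi,g)\,dg,\qquad
E(\Phi,\omega,g)=\int_{[Z]}\omega(z)\,\theta(\Phi,zg)\,dz .
\end{equation}
(We omit the unitary normalization of \cite{Sa}, which only shifts $\omega$.) The \emph{weak conjecture} \cite[3.2.4]{Sa} predicts that $\mathcal P$ is meromorphic in $\omega$. The \emph{strong conjecture} \cite[3.2.2]{Sa} predicts the same for the $X$-Eisenstein series $E$.

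The main theorem of that paper \cite[Theorem 4.1.3]{Sa} is the weak conjecture for ``pre-flag bundles'' of split groups, under three hypotheses: $X$ is wavefront, its arithmetic multiplicity is trivial, and a certain partial $L$-function is meromorphic. Our results are the following.
\begin{itemize}
\item The weak conjecture holds for \emph{every} pre-flag bundle, and for a larger Schwartz space than that of \cite{Sa} (Theorem \ref{main}).
\item It holds for \emph{every} smooth affine spherical variety, whether or not $G$ is split, for all $\Phi\in C_c^\infty(X(\A))$. The poles are simple and lie on explicit hyperplanes, and in the presence of a fibrewise eigen-volume form there is a functional equation (Theorem \ref{smooth}).
\item In these theorems $\mathcal P$ cannot be replaced by $E$. For $X=\Mat_{m\times n}$ with $m,n\ge3$, the series $E$ has a natural boundary for generic archimedean data (Theorem \ref{boundary}).
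\end{itemize}

\subsection{Background on the methods}
On a pre-flag bundle, the theory of Eisenstein series controls a sum over an open set $\tilde X^+$ which is in general larger than $X^+$. One must show that the additional orbits contribute nothing. This is usually done one example at a time, by finding in each stabilizer the unipotent radical of a proper parabolic, sometimes after Fourier expansion; see \cite{Loh} for recent instances. Sakellaridis showed that such a radical always exists in the wavefront case \cite[Proposition 4.4.3]{Sa}. In general it does not (Example \ref{example}).

We prove that the contribution vanishes nonetheless (Theorem \ref{vanishing}). The normal bundle of a boundary orbit is again spherical. Its dilations place the relevant periods in continuous families, which a single irreducible representation cannot support. The theorem also explains some of the vanishing periods found by Jacquet and Rallis \cite{JR} and by Ash, Ginzburg and Rallis \cite{AGR}.

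Since \cite{Sa}, basic functions have been computed for reductive monoids \cite{BNS} and for a large class of varieties with full dual group \cite{SW}. Li \cite{Li} has developed the formalism of these zeta integrals, and summation formulae have been proved for particular families, for instance in \cite{GL,GGH}. We know of no general treatment of non-wavefront varieties.

\subsection{Comments}
The hypothesis on the $L$-function is removed by a known theorem of Langlands \cite{La} and Shahidi \cite{Sh}, whose proof we recall. The passage to Eisenstein series on the fibres follows \cite[\S4.4]{Sa}.

If one local component of $\Phi$ is supported in $X^+$, the boundary orbits disappear for a trivial reason. This happens at the archimedean places for the space literally specified in \cite[\S4.1]{Sa}. The vanishing theorem is needed for all other test functions, such as those giving the spherical sections of classical Rankin--Selberg integrals.

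The same distinction limits Theorem \ref{boundary}. The strong conjecture asks for the existence of \emph{some} Schwartz space. We show that the standard one fails, while a smaller one works for smooth $X$ (Remark \ref{small}). We do not settle the strong conjecture for the affine closure of $U_P\bs G$. Nor do we treat arbitrary singular $X$, where by \cite{BNS} the problem includes the continuation of general Langlands $L$-functions.

\section{Elements of the theory}

\subsection{Spherical varieties}\label{sph}
Groups act on the right. Groups, representations and algebraic characters are defined over $k$ unless otherwise stated, and $G$ need not be split. We use two geometric facts, both over $\bar k$.
\begin{itemize}
\item A Borel subgroup has finitely many orbits on a spherical variety \cite{Br}. Hence there are finitely many $G$-orbits, all spherical, and a spherical subgroup has finitely many orbits on the flag variety.
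\item The normal and conormal bundles of a $G$-orbit in a smooth spherical variety are spherical $G$-varieties \cite{Pa}.
\end{itemize}

\subsection{Cusp forms}
Write $\A$ for the adeles of $k$ and $[H]=H(k)\bs H(\A)$. Fix a height $\|\cdot\|$ on each group, and put $\|h\|_{[H]}=\inf_{\gamma\in H(k)}\|\gamma h\|$. By a \emph{cusp form} we mean a finite sum of right $G(\A)$-translates of $K$-finite vectors in irreducible cuspidal representations.

If $\phi$ has unitary central character, and $\bar g$ is the image of $g$ in $\bar G=G/Z$, then \cite[I.2.18]{MW}
\begin{equation}\label{decay}
|\phi(g)|\ll_N\|\bar g\|_{[\bar G]}^{-N}\qquad\text{for all }N.
\end{equation}
When $H\bs G$ is quasi-affine, $\|h\|_{[H]}$ is bounded by a multiple of a power of $\|h\|_{[G]}$ \cite[Proposition A.1.1]{BP}. Consequently, if $H$ is connected without non-trivial characters, or if $G$ is semisimple and $H$ is reductive, then
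\begin{equation}\label{decayH}
|\phi(hg)|\ll_N\|h\|_{[H]}^{-N}\qquad(h\in H(\A)),
\end{equation}
for all $N$, locally uniformly in $g$.

\subsection{Negligible subgroups}
For a subgroup $H\subset G$, let $H^\flat$ be its largest connected subgroup without non-trivial characters. It is the preimage of the anisotropic part of the maximal torus quotient of $H^0$. Thus $H^0/H^\flat$ is a split torus, $H^\flat\bs G$ is quasi-affine, and $[H^\flat]$ has finite invariant volume. If $H^\flat\subset H'\subset H$, then $H'^\flat=H^\flat$.

\begin{definition}
The subgroup $H$ is \emph{negligible} if $\int_{[H^\flat]}\phi(h)\,dh=0$ for every cusp form $\phi$ on $G$.
\end{definition}

\begin{lemma}\label{unfold}
Let $H\subset J\subset G$, with $H$ negligible and $J(\A)$ unimodular. Let $\Psi$ be a left $H(\A)$-invariant function on $J(\A)$. Then $\int_{H(k)\bs J(\A)}\phi\Psi=0$ whenever the integral converges absolutely.
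\end{lemma}

\begin{proof}
The group $\Gamma=H(k)H^\flat(\A)$ is closed and unimodular, and $H(k)\bs\Gamma=[H^\flat]$. Integrate over this space first.
\end{proof}

\section{Pre-flag bundles and the Rankin--Selberg method}

\subsection{Pre-flag bundles}
Let $G=L\cdot G'$ be an almost direct product of connected subgroups, with $L$ split and $Z\subset L$. Thus $G'$ is semisimple. Suppose that the spherical variety $X$ is the affine closure of a $G$-stable open subset $\tilde X^+$. Suppose also that $\tilde X^+$ maps equivariantly to an affine homogeneous $G'$-variety $Y$ on which $L$ acts trivially. We call $X$ a \emph{pre-flag bundle} if the fibre $F_y$ over each $y\in Y(k)$ has these properties:
\begin{enumerate}
\item A connected reductive group $\tilde G_y$ acts on $F_y$, commuting with $L$, and $G'_y$ acts through a homomorphism to $\tilde G_y$.
\item Over $\bar k$, the triple $(\tilde G_y,F_y,L)$ is a product of triples
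$$(G_i,\ U_{P_i}\bs G_i,\ M_i)\qquad\text{or}\qquad(G_i,\ [P_i,P_i]\bs G_i,\ M_i^{\rm ab}),$$
where $P_i=M_iU_{P_i}$ is parabolic and $m\in M_i$ acts by left multiplication by $m^{-1}$.
\end{enumerate}
This is the structure used in \cite[\S\S4.1, 4.4]{Sa}. We have dropped the requirements that $G'$ be split and that one reductive group act transitively on all of $\tilde X^+$. We may assume $Y(k)\ne\emptyset$, since otherwise the theta series is zero. Then $\tilde X^+$ is smooth and $L$ acts freely on it.

As in \cite[Theorem 4.3.2]{Sa}, the basic function at almost every place $v$ is the one furnished by \cite{BFGM}. We take its explicit form as the definition:
$$\Phi_v^0=h_v\star1_{\tilde X^+(\mathfrak o_v)},\qquad\text{where}\quad(h\star\Psi)(x)=\int_L h(l)\Psi(xl^{-1})\,dl.$$
Here $h_v$ is the series in the spherical Hecke algebra of $L(k_v)$ whose Satake transform is a product of local $L$-factors $\prod_jL(a_j,\cdot\,,r_j)$. The finitely many pairs $(r_j,a_j)$ do not depend on $v$. A factor of the first kind in (2) contributes $(\check{\mathfrak u}_{P_i},1)$. A factor of the second kind contributes certain characters of the dual torus of $M_i^{\rm ab}$ occurring in $\check{\mathfrak u}_{P_i}$, with $a_j\in\frac12\ZZ$.

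Let $\mathcal S(X_v)$ be spanned by $C_c^\infty(\tilde X^+(k_v))$ and, where $\Phi_v^0$ is defined, by its $G(k_v)$-translates. Let $\mathcal S(X(\A))$ be the restricted tensor product. The space in \cite{Sa} has $X^+$ in place of $\tilde X^+$ in the first summand, so it is contained in ours. A character $\omega$ is \emph{sufficiently positive} if $|\omega|$, pulled back to $\prod P_i$, lies deep enough in the positive chamber.

\begin{theorem}\label{main}
Let $X$ be any pre-flag bundle, $\Phi\in\mathcal S(X(\A))$, and $\phi$ a cusp form on $G$. Then $\mathcal P(\Phi,\phi,\omega)$ converges absolutely for sufficiently positive $\omega$, and continues meromorphically to all idele class characters of $G$.
\end{theorem}

Define $\tilde\theta$ and $\tilde{\mathcal P}$ as in (\ref{integrals}), but summing over $\tilde X^+(k)$. We first prove the theorem for $\tilde{\mathcal P}$, and then show that $\tilde{\mathcal P}=\mathcal P$.

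\subsection{The auxiliary $L$-function}
The following result requires no genericity assumption.

\begin{lemma}[Langlands \cite{La}, Shahidi \cite{Sh}]\label{langlands}
Let $M$ be a Levi subgroup of a split reductive group $G_1$, and $\tau$ an irreducible cuspidal representation of $M(\A)$. Let $r_\beta\subset\check{\mathfrak g}_1$ be the weight space of a non-zero weight $\beta$ of $Z(\check M)^0$. Then $L^S(s,\tau,r_\beta)$ is meromorphic on $\CC$.
\end{lemma}

\begin{proof}
The connected centralizer of $\ker\beta$ in $\check G_1$ has Lie algebra $\check{\mathfrak m}\oplus\bigoplus_{j\in\ZZ\smallsetminus0}r_{j\beta}$. It is dual to a split group in which $M$ is a maximal proper Levi subgroup. By Langlands' computation, the global intertwining operator of that group is
$$\prod_{j\ge1}\frac{L^S(js,\tau,r_{j\beta})}{L^S(1+js,\tau,r_{j\beta})}$$
times the local operators at $S$. The global and local operators are meromorphic and not identically zero, so this product is meromorphic. By induction on the largest $j$ with $r_{j\beta}\ne0$, so are its factors with $j\ge2$. Hence $L^S(s,\tau,r_\beta)/L^S(s+1,\tau,r_\beta)$ is meromorphic, which continues $L^S(s,\tau,r_\beta)$ one unit strip at a time.
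\end{proof}

\subsection{Eisenstein series on the fibres}
Let $\phi_1$ belong to an irreducible unitary cuspidal representation $\tau$ of $L(\A)$. Let $\omega$ range over the characters $|\cdot|^\lambda$, $\lambda\in\operatorname{Hom}(L,\Gm)\otimes\CC$. For $y\in Y(k)$, $\tilde g\in\tilde G_y(\A)$ and $g\in G'(\A)$, put
\begin{equation}\label{fibre}
\mathcal E_y(\tilde g,g,\omega)=\int_{[L]}\phi_1\omega(l)\sum_{x\in F_y(k)}\Phi(xl\tilde g\cdot g)\,dl.
\end{equation}

\begin{proposition}\label{eis}
Let $\Phi\in C_c^\infty(\tilde X^+(\A))$, and let $g$ range over a compact set.
\begin{enumerate}
\item For sufficiently positive $\omega$, the expression (\ref{fibre}) with absolute values inserted, and with $\phi_1$ replaced by $1$, is $O(\|\tilde g\|^N)$ for some $N$.
\item $\mathcal E_y$ is meromorphic in $\omega$. Near any point there are a holomorphic function $d\not\equiv0$ and an $N$ such that $d(\omega)\mathcal E_y$ is holomorphic and $O(\|\tilde g\|^N)$.
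\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that there is a point $x\in F_y(k)$. The stabilizer of $xL$ in $\tilde G_y$ is a parabolic $P=MU$, and $xp=x\kappa(p)^{-1}$ defines a surjection $\kappa:P\to L$. Its kernel on $M$ is semisimple, so $\omega\circ\kappa$ ranges over all the usual spectral parameters for $P$. The set $F_y(k)$ is an $L(k)$-torsor over $P(k)\bs\tilde G_y(k)$. Therefore
$$\mathcal E_y(\tilde g,g,\omega)=\sum_{\gamma\in P(k)\bs\tilde G_y(k)}f_{\omega,g}(\gamma\tilde g),\qquad
f_{\omega,g}(\tilde g)=\int_{L(\A)}\phi_1\omega(l)\,\Phi(xl\tilde g\cdot g)\,dl.$$
The last integrand has compact support. Hence $f_{\omega,g}$ is a smooth section of fixed level, entire in $\omega$ and continuous in $g$. It is induced from twists of the square-integrable automorphic representation $\tau\circ\kappa$ of $M(\A)$.

With $1,|\omega|,|\Phi|$ in place of $\phi_1,\omega,\Phi$, the section is dominated by the spherical section induced from $|\omega|\circ\kappa$. This gives (1), by \cite[II.1.5]{MW}. For (2) we use Langlands' continuation of Eisenstein series, in the form proved for smooth sections by Lapid \cite[Theorem 2.2]{Lap}. It says that locally in the parameter, after clearing a denominator, the series is holomorphic and bounded by $\|\tilde g\|^N$ times a continuous seminorm of the section.
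\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{proof}
Absorbing a fixed character into $\phi$, we may assume that $\omega=|\cdot|^\lambda$.

\emph{Step 1: reduction to a direct product.} Let $\iota:L\times G'\to G$ be the product map. The subgroup $G(k)\,\iota(L(\A)\times G'(\A))$ is closed, normal and cocompact in $G(\A)$, and contains $G(k_\infty)^0$. So, given a compact open $K_f\subset G(\A_f)$, there are $c>0$ and finitely many $g_i\in G(\A)$ with
$$\int_{[G]}F=c\sum_i\int_{[L\times G']}F(\iota(h)g_i)\,dh$$
for all right $K_f$-invariant $F$ which are integrable or non-negative. Each function $\phi(\iota(\cdot)g_i)$ is a finite sum of products of cusp forms. After translating $\Phi$ and shifting $\lambda$, we may therefore integrate over $[L]\times[G']$, with $\phi=\phi_1\otimes\phi_2$ and $\phi_1\in\tau$ as above.

\emph{Step 2: reduction to compact support.} Every $\Phi\in\mathcal S(X(\A))$ is a finite sum of functions $h\star\Phi'$, with $\Phi'\in C_c^\infty(\tilde X^+(\A))$ and $h=\bigotimes_{v\notin S}h_v'$. Here $h'_v$ is a $G(k_v)$-conjugate of $h_v$, equal to $h_v$ for almost all $v$.

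The $h_v$ are non-negative \cite{Lus}. The integral $\int h|\omega|$ is a product of shifted partial zeta functions, and is finite for sufficiently positive $\omega$. As $\phi_1$ is bounded, absolute convergence for $h\star\Phi'$ follows from that for $\Phi'$ with $\phi_1$ replaced by $1$.

Moving $h$ onto $\phi_1\omega$ has two effects. It averages $\phi_1$ over a compact subgroup of $L(\A_f)$, and it multiplies the integral by $\prod_jL^S(a_j,\tau\otimes\omega,r_j)$, up to finitely many Euler factors. This product consists of Hecke $L$-functions and of factors $L^S(1+\langle\beta,\lambda\rangle,\tau,r_\beta)$. It is meromorphic by Lemma \ref{langlands}. We may thus assume that $\Phi\in C_c^\infty(\tilde X^+(\A))$.

\emph{Step 3: integration over the base.} Unfolding the sum over $Y(k)$ gives
$$\tilde{\mathcal P}=\sum_{y\in Y(k)/G'(k)}\int_{G'_y(k)\bs G'(\A)}\phi_2(g)\,\mathcal E_y(1,g,\omega)\,dg.$$
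The integrand vanishes unless $yg$ lies in a fixed compact subset of $Y(\A)$. By finiteness of the class number of $G'$, every contributing orbit meets a fixed compact subset of $Y(\A_f)$. Since $Y$ is a closed orbit in a representation of $G'$, there are finitely many such orbits \cite[Theorem 6.9]{BHC}.

Fix $y$ and put $H=(G'_y)^0$. This group is reductive because $Y$ is affine. The map $H\bs G'\to Y$ is finite, and $H(\A)\bs G'(\A)$ is open and closed in $(H\bs G')(\A)$ because $H$ is connected. So the integrand is supported in $H(\A)C$ for a compact set $C$ independent of $\omega$. Choose $\alpha\in C_c(G'(\A))$ with $\alpha\ge0$ and $\int_{H(\A)}\alpha(hg)\,dh=1$ for $g\in C$. The term indexed by $y$ equals
$$\frac1{[G'_y(k):H(k)]}\int_{G'(\A)}\alpha(g)\int_{[H]}\phi_2(hg)\,\mathcal E_y(h,g,\omega)\,dh\,dg.$$
By $H(k)$-invariance, the bounds of Proposition \ref{eis} hold with $\|h\|_{[H]}$. Together with (\ref{decayH}), part (1) gives absolute convergence, which justifies all the rearrangements above. Part (2) gives the meromorphic continuation of $\tilde{\mathcal P}$.

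\emph{Step 4: the boundary.} Return to the original group $G$. In the domain of convergence,
$$\tilde{\mathcal P}-\mathcal P=\sum_{x\in(\tilde X^+\smallsetminus X^+)(k)/G(k)}\int_{G_x(k)\bs G(\A)}\phi\omega(g)\,\Phi(xg)\,dg.$$
Each $x$ is a smooth point with $G_x\cap Z=1$. Every term therefore vanishes, by Lemma \ref{unfold} and Theorem \ref{vanishing} below.\qed

\subsection{Negligible orbits}

\begin{theorem}\label{vanishing}
Let $G$ be any connected reductive group over $k$, and $X$ any spherical $G$-variety, not necessarily affine. Let $x\in X(k)$ be a smooth point outside the open orbit, with $G_x\cap Z$ finite. Then $G_x$ is negligible.
\end{theorem}

The theorem rests on two propositions.

\begin{proposition}\label{character}
Let $H\subset G$ with $H\cap Z$ finite. Suppose that there is a surjective character $\nu:H\to\Gm$ whose kernel is spherical in $G$. Then $H$ is negligible.
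\end{proposition}

\begin{proposition}\label{vectors}
Let $H\subset G$, and let $V\ne0$ be a representation of $H$. If the stabilizer $H_u$ is negligible for every $u\in V(k)\smallsetminus0$, then so is $H$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{vanishing}]
Let $H=G_x$, and let $V\ne0$ be the normal space at $x$ to the orbit of $x$. By \S\ref{sph}, the normal bundle $V\times^HG$ has finitely many $G$-orbits, all spherical. The connected group of dilations permutes these orbits, so it preserves each of them.

Let $u\in V(k)\smallsetminus0$, and let $H'\subset H$ be the stabilizer of the line through $u$. By the previous paragraph, $H'$ acts on this line by a surjective character, whose kernel $H_u$ is spherical. So $H'$ is negligible by Proposition \ref{character}. Since $H'^\flat\subset H_u\subset H'$, the group $H_u$ is negligible too. Now apply Proposition \ref{vectors}.
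\end{proof}

\begin{proof}[Proof of Proposition \ref{character}]
We may assume that $H$ is connected and that $\phi$ lies in an irreducible unitary cuspidal representation $\pi$. Put
$$A=H(k)H^\flat(\A)\bs H(\A),\qquad F_\phi(a)=\int_{[H^\flat]}\phi(ha)\,dh.$$
Then $F_\phi$ is a continuous function on the locally compact abelian group $A$. We show that it has a Laplace transform, and then that this transform vanishes.

Let $\bar H$ be the image of $H$ in $\bar G$; the map $H\to\bar H$ is an isogeny. The split torus $\bar H/\bar H^\flat$ acts faithfully on the quasi-affine variety $\bar H^\flat\bs\bar G$, so its weights on regular functions span its rational character space. Viewing such functions in $k[\bar G]$, we obtain characters $\chi_1,\dots,\chi_d$ forming a basis of $\operatorname{Hom}(H,\Gm)\otimes\QQ$, and non-zero rational vectors $u_i$ in representations of $\bar G$, with $u_ih=\chi_i(h)u_i$.

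Heights of non-zero rational vectors are bounded below. Hence, for some $c>0$ and all $h\in H(\A)$, $\gamma\in\bar G(k)$,
$$|\chi_i(h)|\,\|u_i\|=\|(u_i\gamma^{-1})\,\gamma\bar h\|\gg\|\gamma\bar h\|^{-c}.$$
By (\ref{decay}) and the finite volume of $[H^\flat]$, it follows that
$$|F_\phi(a)|\ll_N\prod_i\min(1,|\chi_i(a)|)^N\qquad\text{for all }N.$$
The homomorphism $(|\chi_i|)_i:A\to\RR_{>0}^d$ is surjective with compact kernel. Therefore
$$\ell_\xi(\phi)=\int_AF_\phi(a)\,\xi(a)^{-1}\,da$$
converges, locally uniformly in $\xi$, for the characters $\xi$ of $A$ such that $|\xi|=\prod|\chi_i|^{t_i}$ with all $t_i>0$. It defines an $(H(\A),\xi)$-equivariant functional on $\pi$.

Fix such a $\xi$, and consider $\xi|\nu|^s$ for small real $s$. Choose a finite place $v$ at which $G$ is split and $\pi_v$ is unramified. Then $\pi_v$ is a quotient of a principal series representation, which we filter by the finitely many $H(k_v)$-orbits on the flag variety. Suppose that $\ell_{\xi|\nu|^s}\ne0$. By Frobenius reciprocity \cite{BZ}, for one of the finitely many orbit representatives $b$, the restriction of $|\nu|^s$ to $H_b(k_v)$ equals a character which does not depend on $s$.

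The orbits of $\ker\nu$ in $bH$ are parametrized, over an algebraic closure, by $\Gm/\nu(H_b)$. They are finite in number because $\ker\nu$ is spherical. Thus $\nu(H_b)=\Gm$, and $|\nu|$ is non-trivial on $H_b(k_v)$. Each $b$ therefore allows at most one real $s$.

So $\ell_{\xi|\nu|^s}=0$ for all but finitely many small $s$, and $\ell_\xi=0$ by continuity. This holds for all the $\xi$ under consideration. The integrable function $F_\phi|\xi|^{-1}$ then has zero Fourier transform, and $F_\phi=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{vectors}]
Put $J=H^\flat$. Each $J_u$ with $u\ne0$ is negligible, since $(H_u)^\flat\subset J_u\subset H_u$. Choose $f\in C_c^\infty(V(\A))$ with $f(0)=0$ and $\int f=1$, for the measure giving $V(k)$ covolume one. Let $t\in(0,1]$ act by scaling the archimedean components. With $D=\dim_\QQ V(k)$, put
$$\Theta_t(h)=t^D\sum_{u\in V(k)\smallsetminus0}f(t\,uh),\qquad h\in[J].$$
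Counting lattice points in a box shows that this sum, even with $|f|$ in place of $f$, is $O(\|h\|_{[J]}^N)$ for some $N$, uniformly in $t$. By (\ref{decayH}) we may split it into $J(k)$-orbits and unfold. Lemma \ref{unfold} gives $\int_{[J]}\phi\,\Theta_t=0$.

Now $J$ acts on $V$ with determinant one, so the Riemann sum $\Theta_t(h)$ tends to $1$ as $t\to0$. By dominated convergence, $\int_{[J]}\phi=0$.
\end{proof}

\begin{remark}
Neither smoothness nor the finiteness of $G_x\cap Z$ can be omitted from Theorem \ref{vanishing}. For the first, take the vertex of the cone $q=0$, for $G=\operatorname{SO}(q)$ with $q$ anisotropic in at least three variables. For the second, take a point on the zero section of the Rankin--Selberg variety $k^n\times^{\GL_n}(\GL_n\times\GL_n)$.
\end{remark}

\section{Smooth affine spherical varieties}

\subsection{Poles and functional equation}
Let $G$ be any connected reductive group, and let $X$ be a smooth affine spherical $G$-variety with $Z=\mathcal Z(X)$. By Luna's theorem \cite{Lu}, $X$ is an equivariant vector bundle over its closed orbit $X_0$. This structure is defined over $k$. Indeed $\bar k[X]$ is multiplicity-free, and the degree of each irreducible summand is its order of vanishing along $X_0$.

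Let $R$ be the algebra of equivariant endomorphisms of the bundle. Its unit group $T$ lies in $\mathcal Z(X)=Z$, and is the subgroup of $Z$ acting trivially on $X_0$. Since $T$ is a torus, $R$ is a product of number fields $k_i$. Accordingly $X=\bigoplus_iX_i$, with $X_i$ of some rank $d_i$ over $k_i$.

Here we let $\mathcal S(X(\A))$ consist of the smooth functions which have compact support over $X_0(\A)$ and are Schwartz--Bruhat along the fibres, uniformly with all derivatives. It contains $C_c^\infty(X(\A))$.

\begin{theorem}\label{smooth}
Let $\Phi\in\mathcal S(X(\A))$, and let $\phi$ be a cusp form with a central character. Let $\chi$ be the central character of $\phi\omega$, and $\chi_i$ its restriction to $\A_{k_i}^\times$.
\begin{enumerate}
\item $\mathcal P(\Phi,\phi,\omega)$ converges absolutely when $|\chi_i|=|\cdot|^{t_i}$ with $t_i>d_i$ for all $i$. It continues meromorphically, with at most simple poles along the hyperplanes $\chi_i=1$ and $\chi_i=|\cdot|^{d_i}$.
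\item Suppose that the bundle has a fibrewise volume form which $G$ multiplies by a character $\delta$, as it does when $X$ is a vector space. If $\hat\Phi$ is the fibrewise Fourier transform, a function on the dual bundle, then
$$\mathcal P(\Phi,\phi,\omega)=\mathcal P(\hat\Phi,\phi,\omega|\delta|^{-1}).$$
\end{enumerate}
\end{theorem}

\begin{proof}
Take $L=Z$, $G'=[G,G]$ and $Y=X_0/Z$. Let $\tilde X^+$ be the open set where $Z$ acts freely. Its rational points are the vectors with non-zero component in every $X_i$. Steps 1, 3 and 4 of \S\ref{proof} apply without change, and Step 2 is not needed. It remains to prove Proposition \ref{eis} for the present $\Phi$, with the stated domain and poles.

Suppose $F_y(k)\neq\emptyset$, and let $V=\bigoplus V_i$ be the fibre of $X$ at a rational point of $X_0$ over $y$. The fibre of $X$ over $y$ is $V\times^TZ$. The group $G'_y$ acts on it through $\tilde G_y=(\GL_R(V)\times Z)/T$, the group of bundle automorphisms commuting with $Z$.

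For $\Psi\in\mathcal S(V_i(\A))$, put
$$D_i(\Psi)=\int_{k_i^\times\bs\A_{k_i}^\times}\chi_i(t)\sum_{u\in V_i(k)\smallsetminus0}\Psi(ut)\,dt.$$
This converges absolutely for $t_i>d_i$. By Poisson summation, as in Tate's thesis and \cite[\S4]{JS2}, it is a meromorphic family of tempered distributions. Its poles are simple, and occur at $\chi_i=1$ and $\chi_i=|\cdot|^{d_i}$. It is unchanged by $(\Psi,\chi_i)\mapsto(\hat\Psi,|\cdot|^{d_i}\chi_i^{-1})$.

Let $D=\bigotimes_iD_i$. By Hilbert's Theorem 90, any $\tilde g\in\tilde G_y(\A)$ is a product $az'$ with $a\in\GL_R(V)(\A)$ and $z'\in Z(\A)$. Up to a constant,
$$\mathcal E_y(az',g,\omega)=\chi(z')^{-1}\int_{T(\A)\bs Z(\A)}\chi(z)\,D\bigl(u\mapsto\Phi(uaz\cdot g)\bigr)\,dz.$$
The integrand has compact support. Modulo $\GL_R(V)(k)$ we may keep the finite part of $a$ in a compact set, and Schwartz seminorms grow polynomially in its archimedean part. This gives the required bounds and proves (1).

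The dual bundle is spherical by \S\ref{sph}, so the same argument applies to it. The Fourier transform of $u\mapsto\Phi(ug)$ is $\xi\mapsto|\delta(g)|^{-1}\hat\Phi(\xi g)$. Inserting the functional equation of $D$ into the integrals of Step 3, which converge away from the poles, gives (2).
\end{proof}

\begin{remark}\label{small}
The proof shows that $\int_{[Z]}\omega(z)\tilde\theta(\Phi,zg)\,dz$ is meromorphic, being a finite sum of terms $\mathcal E_y$ for a translate of $\Phi$. So for smooth $X$ the series $E(\Phi,\omega,g)$ is meromorphic whenever one local component of $\Phi$ is supported in $X^+$.
\end{remark}

\subsection{Two examples}

\begin{example}\label{example}
Let $H_1=\{(a,b)\in\GL_2^2:\det a=\det b\}\subset\GSp_4$. Put $G=\GSp_4^2/\Gm$ and $H=H_1^2/\Gm$, with $\Gm$ embedded diagonally. Let $((a,b),(a',b'))$ act on $\Mat_2$ by $x\mapsto b^{-1}xb'$, and put $X=\Mat_2\times^HG$.

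The group $H_1$ has an open orbit on the flag variety of $\GSp_4$, and a stabilizer there projects isomorphically onto a Borel subgroup of the second $\GL_2$. It follows that $X$ is spherical, and that the generic Borel stabilizer is a one-dimensional torus. In particular, the arithmetic multiplicity is trivial.

For a matrix $x$ of rank one, $G_x^\flat$ is the image of $(\SL_2\times\mathbb G_a)^2$. Its unipotent subgroups inside either copy of $\Sp_4$ have dimension at most two. So $G_x$ contains the unipotent radical of no proper parabolic. The argument of \cite[\S4.4]{Sa} does not apply to $X$, while Theorem \ref{smooth} does.
\end{example}

\begin{example}
Let $G=\SL_{2n}$ act on the pairs $(A,u)\in\wedge^2k^{2n}\oplus k^{2n}$ such that $A$ has Pfaffian one. By Pieri's rule, the coordinate ring contains each irreducible representation once, so the variety is spherical. The stabilizer of $(A,0)$ is $\Sp_{2n}$. Theorem \ref{vanishing} thus recovers the vanishing of symplectic periods of cusp forms \cite{JR}.
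\end{example}

\section{A natural boundary for an $X$-Eisenstein series}

\subsection{Spaces of matrices}
Let $k=\QQ$, $X=\Mat_{m\times n}$ with $m\le n$, and $G=(\GL_m\times\GL_n)/\Gm$. For $m=n\ge2$ this is the variety of Godement and Jacquet, which satisfies all the hypotheses of \cite[Theorem 4.1.3]{Sa}.

Let $\mathbb S$ be the Euclidean unit sphere in $X(\RR)$. For $f\in C^\infty(\mathbb S)$ and $\Re s>mn$, put
$$\zeta(f,s)=\sum_{x\in X(\ZZ),\ \operatorname{rank}x=m}f(x/\|x\|)\,\|x\|^{-s}.$$
Choose $0\ne\eta\in C_c^\infty(\RR_{>0})$, with Mellin transform $\hat\eta$. Let $\Phi_\infty(x)=\eta(\|x\|)f(x/\|x\|)$, and let $\Phi_p$ be the basic function $1_{X(\ZZ_p)}$ for every prime $p$. Then
$$E(\Phi,|\cdot|^s,1)=\hat\eta(s)\,\zeta(f,s).$$

\begin{theorem}\label{boundary}
Let $3\le m\le n$. For all $f$ in a residual subset of $C^\infty(\mathbb S)$, the function $\zeta(f,s)$ has no meromorphic continuation to any connected open set which contains the half-plane $\Re s>mn$ and meets the line $\Re s=(m-1)^2/2$.
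\end{theorem}

\begin{remark}
The condition $m\ge3$ is sharp. For $m=1$ we have $\theta=\tilde\theta$. For $m=2$, the matrices of rank one form a $\Gm$-torsor over a flag variety of $G$, so they contribute an ordinary Eisenstein series. For $m\ge3$, the theorem and Remark \ref{small} show that it matters whether one sums over $X^+(k)$ or over $\tilde X^+(k)$; compare \cite[Remarks 3.2.3(3)]{Sa}.
\end{remark}

By Remark \ref{small}, the sum over all non-zero integer matrices is meromorphic on $\CC$. We may therefore replace $\zeta(f,s)$ by the same sum over $0<\operatorname{rank}x<m$, which we denote by $\zeta_0(f,s)$. Put
$$r=m-1,\qquad e=n-r,\qquad w=\frac sr-\frac{r-1}2.$$
The line in the theorem is $\Re w=\frac12$.

Let $\sigma$ range over the everywhere unramified cuspidal representations of $\operatorname{PGL}_r(\A)$. Write $\Lambda(w,\sigma)=\prod_{i=1}^r\Gamma_\RR(w+\mu_i)\cdot L(w,\sigma)$ and $C_\sigma=\prod_i(2+|\mu_i|)$. We use the following standard facts.
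\begin{itemize}
\item Since $r\ge2$, there are infinitely many $\sigma$ \cite{LV}. Only finitely many have $C_\sigma$ below a given bound.
\item $\Lambda$ is entire of order one, and $|\Lambda(w,\sigma)|=|\Lambda(1-\bar w,\sigma)|$ \cite{GJ}.
\item The zeros of $\Lambda$ lie in $0<\Re w<1$ \cite{JS1}.
\item $|\Re\mu_i|\le\frac12$, and the Satake parameters at $p$ have modulus at most $p^{1/2}$ \cite{JS2}.
\end{itemize}

The theorem follows from two propositions.

\begin{proposition}\label{test}
For each $\sigma$ there is an entire function $s\mapsto f^{(s)}\in C^\infty(\mathbb S)$ such that, for $\Re s>mn$,
$$\zeta_0(f^{(s)},s)=\frac{L(w-1,\sigma)\,L(w-e,\sigma)}{L(w,\sigma)}.$$
\end{proposition}

\begin{proposition}\label{zeros}
Let $U\subset\CC$ be a connected open set which meets both $\Re w>2$ and $\Re w=\frac12$. For all but finitely many $\sigma$, the function $\Lambda(w,\sigma)$ has a zero in $U$.
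\end{proposition}

\begin{proof}[Proof of Theorem \ref{boundary}]
Fix a disc $\Delta$ on whose closure $\Re s>mn$ and $\Re w>2$. Let $\Omega\supset\Delta$ be a connected finite union of discs with rational centres and radii which meets the line. Any open set as in the theorem contains the closure of such an $\Omega$, and there are countably many choices of $\Omega$.

Let $\mathcal A_N$ be the set of $f$ with the following property: for some monic polynomial $Q$ of degree at most $N$, with zeros in $\bar\Omega$, the function $Q\,\zeta_0(f,\cdot)$ extends from $\Delta$ to a holomorphic function on $\Omega$ bounded by $N$. This set is closed, by Montel's theorem. Every $f$ for which $\zeta_0$ continues to a neighbourhood of $\bar\Omega$ lies in some $\mathcal A_N$. It therefore suffices to show that $\mathcal A_N$ has empty interior.

Suppose it does not. Every $f$ is then a multiple of a difference of two elements of $\mathcal A_N$. So $\zeta_0(f,\cdot)$ extends meromorphically to $\Omega$, with at most $2N$ poles counted with multiplicity. The polar divisor of a generic linear combination of two such functions is the maximum of their polar divisors. Hence a polar divisor of maximal degree dominates all the others. Let $Q_0$ be a polynomial with this divisor.

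By the closed graph theorem, $f\mapsto Q_0\,\zeta_0(f,\cdot)$ is a continuous map from $C^\infty(\mathbb S)$ to the holomorphic functions on $\Omega$. Thus $Q_0(s)\,\zeta_0(f^{(s)},s)$ is holomorphic on $\Omega$ for every entire family $f^{(s)}$.

Let $U$ be the image of $\Omega$ in the $w$-plane, and let $\rho\in U$ be a zero of $\Lambda(\cdot,\sigma)$. Then $L(\rho,\sigma)=0$. By Proposition \ref{test}, either $\rho$ corresponds to a zero of $Q_0$, or $L(\rho-j,\sigma)=0$ for some $j\in\{1,e\}$. In the second case $\Lambda(\rho-j,\sigma)\ne0$, so $\rho-j$ is a pole of a gamma factor, and $\rho\in-\mu_i+\ZZ$ for some $i$.

Choose an infinite sequence of $\sigma$ along which each $\mu_i$ either converges or satisfies $|\Im\mu_i|\to\infty$. Since $U$ is bounded, there is a finite set $\Sigma$ such that the zeros in $U$ eventually lie in any given neighbourhood of $\Sigma$. Choose a connected open set with compact closure in $U\smallsetminus\Sigma$ which meets both $\Re w>2$ and $\Re w=\frac12$. It is eventually free of zeros, contradicting Proposition \ref{zeros}.
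\end{proof}

\subsection{Proof of Proposition \ref{test}: matrices of corank one}
Let $\Gamma=\GL_r(\ZZ)$. Let $\phi$ be a right translate of the spherical vector of $\sigma$, viewed as a function on $\Gamma\bs\GL_r(\RR)/\RR_{>0}$ and normalized by $\phi(1)=1$. By a theorem of Harish-Chandra, $\phi=\phi*\alpha$ for a smooth compactly supported $\alpha$. Put $\kappa=(1_{\mathcal F}\phi)*\alpha$, where $\mathcal F$ is a fundamental domain for $\Gamma$ inside a Siegel set. Then
$$\sum_{\gamma\in\Gamma}\kappa(\gamma A)=\phi(A),$$
and $\kappa$ and its left-invariant derivatives are $O\bigl((|\det A|^{1/r}/\|A\|)^N\bigr)$ for all $N$.

Write $x=\left(\begin{smallmatrix}A&B\\c&d\end{smallmatrix}\right)$, with $A$ of size $r\times r$. Choose non-negative smooth compactly supported functions $u$ on $\Mat_{r\times e}(\RR)$ and $u'$ on $\RR^r$ whose integer translates sum to $1$. Choose $\psi\in C_c^\infty(\RR^e)$ with $\psi(0)=1$. For $\det A\ne0$, put
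$$F^{(s)}(x)=|\det A|^{-s/r}\,\kappa(A)\,u(A^{-1}B)\,u'(cA^{-1})\,\psi\!\left(\frac{d-cA^{-1}B}{|\det A|^{1/r}}\right),$$
and extend it by zero. This function is homogeneous of degree $-s$, and $\|x\|\ll\|A\|$ on its support. Near $\mathbb S$ all its derivatives are therefore $O(|\det A|^N)$ for every $N$, locally uniformly in $s$. So $f^{(s)}=F^{(s)}|_{\mathbb S}$ is an entire family in $C^\infty(\mathbb S)$.

If $\det A\ne0$, then $x$ has rank less than $m$ exactly when $d=cA^{-1}B$. For integral $A$, let $C_A=\ZZ^r/A\ZZ^r$. The pairing $cA^{-1}b$ modulo $\ZZ$ identifies integer rows modulo $\ZZ^rA$ with the dual group $\hat C_A$. The row $d$ is integral exactly when the $e$ columns of $B$ lie in $\ker c\subset C_A$. Summing over $B$ and $c$, and then over $\Gamma$, we obtain for large $\Re s$
$$\zeta_0(f^{(s)},s)=\sum_{A}\mathsf N(C_A)\,|C_A|^{-s/r}\phi(A),\qquad \mathsf N(C)=\sum_{c\in\hat C}|\ker c|^e.$$
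Here $A$ runs over the non-singular integer matrices modulo $\Gamma$ on the left.

A function $a$ on isomorphism classes of finite abelian groups defines a Hecke series $\mathsf T_a\phi(g)=\sum_Aa(C_A)\phi(Ag)$. Counting intermediate lattices gives $\mathsf T_a\mathsf T_b=\mathsf T_{a*b}$, where $(a*b)(C)=\sum_{C'\subset C}a(C/C')\,b(C')$. We claim that
\begin{equation}\label{hall}
\sum_{C'\subset C}\mathsf N(C')=\sum_{C''\subset C}|C/C''|\,|C''|^e.
\end{equation}
Indeed, group the pairs $(C',c)$ on the left according to $C''=\ker c$. Those with a given $C''$ correspond to a cyclic subgroup of $C/C''$ with a faithful character. A cyclic group has as many faithful characters as generators, so there are $|C/C''|$ such pairs.

For $a(C)=|C|^{j-s/r}$, the eigenvalue of $\mathsf T_a$ on $\phi$ is $L(w-j,\sigma)$; this is the unramified computation of \cite{GJ}. (Depending on conventions, one starts from the contragredient of $\sigma$.) Multiply (\ref{hall}) by $|C|^{-s/r}$, apply both sides to $\phi$, and evaluate at $1$. This gives
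$$L(w,\sigma)\,\zeta_0(f^{(s)},s)=L(w-1,\sigma)\,L(w-e,\sigma)$$
for large $\Re s$, and hence for $\Re s>mn$.\qed

\subsection{Proof of Proposition \ref{zeros}: accumulation of zeros}
This is a form of the classical principle, going back to Littlewood and Siegel, that zeros become dense as the conductor grows. Suppose that infinitely many $\Lambda(\cdot,\sigma)$ have no zero in $U$. By the Hadamard factorization \cite[\S5.3]{IK},
$$v_\sigma(w):=\Re\frac{\Lambda'}{\Lambda}(w,\sigma)=\sum_\rho\frac{\Re(w-\rho)}{|w-\rho|^2}.$$
This function is harmonic on $U$. By the functional equation, it vanishes at the points of $U$ with $\Re w=\frac12$. Stirling's formula and the bounds on the local parameters give
$$v_\sigma(w)=\tfrac12\log C_\sigma+O(1)$$
on compact subsets of $\Re w\ge2$, uniformly in $\sigma$.

For $w$ in a compact subset of $U$, every zero satisfies $|w-\rho|\gg|2-\rho|$ and $|\Re(w-\rho)|\ll\Re(2-\rho)$. Hence $|v_\sigma(w)|\ll v_\sigma(2)\ll\log C_\sigma$. A subsequence of $v_\sigma/\log C_\sigma$ therefore converges to a harmonic function on $U$. The limit equals $\frac12$ on a non-empty open subset, hence on all of $U$. But it vanishes where $\Re w=\frac12$, a contradiction.\qed

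\end{document}
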